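# Bott periodicity and the range of $K_0$ for C\*-algebras of real rank zero and stable rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countable, directed, weakly divisible interpolation group is the ordered $K_0$-group of a separable C\*-algebra of real rank zero and stable rank one. In particular, every countable simple Riesz group comes from a simple unital algebra of this kind. No form of unperforation is assumed. The proof has three ingredients: (i) universally adjoined operators, (ii) a separation and deformation argument for pencils in these operators, which controls the positive cone of $K_0$, and (iii) a Hahn–Banach theorem for interpolation groups that tolerates perforation.

## 1. Introduction

The subject of this article is a realization problem in the $K$-theory of operator algebras. Let $G$ be a countable partially ordered abelian group which is *directed*, $G=G^+-G^+$, and has the Riesz interpolation property:

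$$x_1,x_2\le y_1,y_2\quad\Longrightarrow\quad x_1,x_2\le z\le y_1,y_2\ \text{ for some } z\in G. \tag{1.1}$$

The problem is to find a separable C\*-algebra $A$ of real rank zero and stable rank one with

$$(K_0(A),K_0(A)^+)\cong(G,G^+).$$

We solve it for all $G$ that are *weakly divisible*, meaning that

$$\text{every } x\in G^+ \text{ has the form } 2y+3z \text{ with } y,z\in G^+. \tag{1.2}$$

A *simple Riesz group* is a nonzero directed interpolation group in which all nonzero positive elements are order units. Every such group other than $(\mathbb Z,\mathbb Z^+)$ is weakly divisible [OPR, §2]. The problem is therefore settled completely in the simple case.

### 1.1. Motivation

A unital C\*-algebra has stable rank one if its invertible elements are dense. It has real rank zero if the invertible self-adjoint elements are dense among the self-adjoint ones [BP]. For a non-unital algebra one passes to the unitization.

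Let $V(A)$ be the monoid of equivalence classes of projections in matrices over $A$. Real rank zero makes $V(A)$ a refinement monoid (see [Zh] and [OPR, §1]), and stable rank one makes it cancellative. Together they give (1.1) for $K_0(A)$. For separable $A$ of real rank zero, weak divisibility of $V(A)$ says that no representation of $A$ has a nonzero compact operator in its image [PR]. It is the usual way of excluding type I behaviour.

The question is whether these algebras obey any law on $K_0$ beyond interpolation. It is the stable rank one case of the *realization problem for real rank zero C\*-algebras*, which asks which refinement monoids have the form $V(A)$. See [ABCPV] for a recent account.

### 1.2. Relation to previous work

Effros, Handelman and Shen [EHS] solved the problem for unperforated groups, where AF algebras suffice. Simple weakly unperforated groups are realized by AH algebras of real rank zero [EG]. Villadsen [Vi] found simple algebras whose $K_0$ is not weakly unperforated, and Elliott and Villadsen [EV] realized many such groups with stable rank one, but without real rank zero. On the algebraic side, simple Riesz groups that are not weakly unperforated exist even inside $\mathbb Q$ [Pa]. Recently, Ara, Bosa, Cantier, Pardo and Vilalta [ABCPV] realized a class of refinement monoids by purely infinite graph algebras of real rank zero. Liu and Zhang [LZ] constructed $\mathcal Z$-stable algebras of real rank zero for which near unperforation fails. We know of no realization theorem in the literature that covers all simple Riesz groups.

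Our constructions have a parallel in the work of Kennedy and Zirnbauer [KZ] on topological insulators. They replace a spectrally flattened Hamiltonian by a subspace $\Gamma$ subject to *pseudo-symmetry* conditions $\langle\Gamma,J_l\Gamma\rangle=0$, where the $J_l$ are Clifford generators. Their diagonal map then removes one such condition by moving $\Gamma$ along a Bott geodesic to an eigenspace of the generator.

The resemblance is twofold. First, our relations, like pseudo-symmetry conditions, are linear in the Gram matrix of a tuple of vectors, so convex separation applies to them. Second, the broken condition keeps a definite sign along our path (3.3), as it does along each half of the geodesic, so the inequalities obtained by separation survive the deformation.

Several tools are borrowed. Building a monoid by universal constructions goes back to Bergman [Be], with a C\*-version in [AG]. Linearization is Higman's trick [Hi], used for loops as in the Atiyah–Bott proof of periodicity [AB]. The separation argument is a form of the S-procedure of control theory [MT]. Our finite-dimensional approximations follow Exel and Loring [EL].

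### 1.3. Results

The first result concerns the algebra obtained from $Q$ by universally adjoining a projection $p$ that flattens a given self-adjoint element. Its $K_0$-group is generated by $K_0(Q)$ and $[p]$, and no new element of $K_0(Q)$ becomes positive (Proposition 3.5).

The second result is order-theoretic. A finite system of inequalities $h_i+j_i\bar p\ge0$, with integer coefficients $j_i$ and one unknown $\bar p\in G$, is solvable once it is consistent in a strict sense (Proposition 4.2). The proof never divides an inequality by an integer, which perforation would forbid.

The third result combines these to assign a value in $G$ to $[p]$. This requires infinitely many inequalities, in several quotients of $G$ at once (Proposition 7.1). Iteration yields the main result, Theorem 8.1: every countable, directed, weakly divisible interpolation group is realized.

### 1.4. Plan of paper

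Section 2 introduces two universal constructions, and Section 3 determines their effect on ordered $K_0$. Section 4 treats linear inequalities. Section 5 describes the data carried through the induction, and Sections 6 and 7 extend these data across the two constructions. Section 8 contains the main theorem and its range of validity. A gluing argument is deferred to the Appendix.

## 2. Universal algebras

In this section and the next, $Q$ is a separable unital C\*-algebra, possibly zero. We write $K_0(Q)^+$ for the image of $V(Q)$. We abbreviate "residually finite-dimensional" to RFD.

**Definition 2.1.** An *extension of class $s$* is the universal unital C\*-algebra $Q'$ generated by a unital homomorphic image of $Q$ and one further element, as follows.

- **Class $s=1$.** Given orthogonal projections $e,f\in Q$, adjoin $v$ with $v^*v=e$ and $vv^*=f$. We write $Q'=Q\langle v\rangle$.
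- **Class $s=2$.** Given $g=g^*\in Q$ and $\delta>0$, put $a_\pm=(\pm g-\delta)_+$. Adjoin a projection $p$ with $pa_+=a_+$ and $pa_-=0$. We write $Q'=Q\langle p\rangle$.

In both cases $\iota:K_0(Q)\to K_0(Q')$ denotes the induced map.

*Remark 2.2.* The index $s$ counts pseudo-symmetries. Let the Pauli matrices $\sigma_l$ act on $H\oplus H$, where $H$ carries a representation of $Q'$. The graph $\Gamma=\{(\xi,v\xi):\xi\in eH\}$ satisfies $\langle\Gamma,\sigma_3\Gamma\rangle=0$. The subspace $\Gamma=pH\oplus(1-p)H$ satisfies $\langle\Gamma,\sigma_1\Gamma\rangle=\langle\Gamma,\sigma_2\Gamma\rangle=0$. Up to a change of basis, the latter is the $(1,1)$ doubling of [KZ, §4.1].

*Remark 2.3.* Both constructions commute with quotients: dividing $Q'$ by the ideal generated by an ideal $I\subset Q$ gives $(Q/I)'$.

In class 2, every representation of $Q$ extends to $Q'$ on the same Hilbert space, by taking for $p$ the spectral projection of $g$ for $(0,\infty)$. Hence $Q\subset Q'$. If the spectrum of $g$ misses $[-\delta,\delta]$, then $Q'=Q$. In general,

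$$g'=a_+-a_-+\delta(2p-1) \tag{2.1}$$

is self-adjoint and invertible, and $\|g'-g\|\le2\delta$.

**Definition 2.4.** Let $\mathcal C(Q)\subset\operatorname{Hom}(K_0(Q),\mathbb Q)$ be the cone of nonnegative rational multiples of rank functions of finite-dimensional representations. An element $\nu\in\mathcal C(Q)$ is *interior* if for each $\mu\in\mathcal C(Q)$ there is a rational $\varepsilon>0$ with $\nu-\varepsilon\mu\in\mathcal C(Q)$.

**Lemma 2.5.** *Let $Q$ be RFD.*

1. *Suppose that $\nu[e]=\nu[f]$ for some interior $\nu$. Then $e=0$ if and only if $f=0$, and $Q\langle v\rangle$ is RFD.*
2. *For fixed $g$, the algebra $Q\langle p\rangle$ is RFD for all but countably many $\delta$.*

*Proof.* Take a representation of $Q'$ on $H$, a unit vector $\zeta_0$, and a \*-polynomial $w$ in $Q$ and the new generator. To evaluate $w\zeta_0$, one applies the generator or its adjoint to finitely many vectors $\zeta$. These vectors, their images under the generator and its adjoint, and $\zeta_0$ generate a $Q$-invariant subspace that is a finite sum of cyclic representations.

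Since $Q$ is RFD, the vector states of its finite-dimensional representations are weak\* dense in its state space. The subspace therefore embeds in an ultraproduct of finite-dimensional representations $\pi_k$ of $Q$. Suppose we extend the $\pi_k$ so that the ultraproduct of the new generators, and its adjoint, act correctly on the vectors $\zeta$. Then $\|w\zeta_0\|\le\sup_k\|\pi_k(w)\|$.

(1) An interior functional is strictly positive on nonzero projections, which gives the first claim. It also lets us add a summand to each $\pi_k$ so that $\pi_k(e)$ and $\pi_k(f)$ have equal rank. Choose an orthonormal basis $(\xi_i)$ of the span of the vectors $e\zeta$ and $v^*\zeta$. Lift $(\xi_i)$ and $(v\xi_i)$ to orthonormal systems in the ranges of $\pi_k(e)$ and $\pi_k(f)$. Any unitary between these ranges that matches the two systems is a suitable extension.

(2) Let $\delta'>\delta$. Let $P_-,P_0,P_+$ be the ultraproducts of the spectral projections of $\pi_k(g)$ for $(-\infty,-\delta')$, $[-\delta',\delta']$ and $(\delta',\infty)$. For any two of our vectors put $\xi=p\zeta$ and $\eta=(1-p)\zeta'$. From $a_-\xi=0=a_+\eta$ we get $P_-\xi=0=P_+\eta$. Hence

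$$\langle P_0\xi,P_0\eta\rangle=\langle\xi,\eta\rangle=0.$$

Let $P'\le P_0$ project onto the span of the finitely many vectors $P_0\xi$. Then $P_++P'$ agrees with $p$ on each $\zeta$. It is an ultraproduct of projections satisfying the relations for $\delta'$.

Write $\|w\|_\delta$ for the norm in $Q\langle p\rangle$ and $\|w\|_\delta^{\rm fd}$ for the supremum over finite-dimensional representations. We have shown that

$$\|w\|_\delta\le\|w\|^{\rm fd}_{\delta'}\le\|w\|_{\delta'}\qquad(\delta<\delta').$$

So the two seminorms of $w$ agree at each continuity point of the monotone function $\delta\mapsto\|w\|_\delta$. Apply this to a countable set of polynomials that is dense in the full unital free product $Q*\mathbb C^2$. ∎

## 3. Homotopy theory for the universal algebras

### 3.1. Linearization and separation

A matrix $L$ over a unital C\*-algebra is *left-invertible* if $L^*L$ is invertible. If such an $L$ has $n$ columns and $FL=L$ for a projection $F$, then $[F]-n[1]\ge0$.

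A *pencil* is an expression

$$L=L_0+L_1v+L_2v^*\quad(s=1),\qquad L=L_+p+L_-(1-p)\quad(s=2),$$

whose coefficients are matrices over $Q$.

We use Bott periodicity in the form of the natural splitting $K_1(C(\mathbb T,Q'))\cong K_1(Q')\oplus K_0(Q')$; see [Bl, §9]. We call the second component of a loop of invertible matrices its *Bott class*. Constant loops have Bott class zero, and $z\mapsto zp+1-p$ has Bott class $[p]$.

**Lemma 3.1.**

1. *If $x\in K_0(Q)$ and $\iota x\ge0$, then there is a projection $F$ over $Q$ with $x=[F]-n[1]$, together with a left-invertible pencil with $n$ columns whose coefficients are fixed by left multiplication by $F$.*
2. *Every element of $K_0(Q')$ is the Bott class of a loop of invertible pencils with continuous coefficients.*

*Proof.* Let $w_0=1,w_1,\dots,w_m$ be words such that $w_k=c_kw_{l(k)}$ for $k\ge1$. Here $l(k)<k$, and $c_k$ is an element of $Q$, the new generator, or its adjoint. Every finite set of words is contained in such a list. To $M=\sum_kM_kw_k$, with $M_k$ matrices over $Q$, associate the pencil

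$$L(\zeta_0,\dots,\zeta_m)=\Big(\sum_kM_k\zeta_k,\ \big(\zeta_k-c_k\zeta_{l(k)}\big)_{k\ge1}\Big).$$

Then

$$L=\begin{pmatrix}M&*\\0&1\end{pmatrix}R,$$

where $R$ is a unipotent triangular matrix that does not depend on the $M_k$. So $L$ is left-invertible, or invertible, whenever $M$ is.

For (1), write $x=[F]-n[1]$. After adding the same number of copies of $1$ to both terms, there is an isometry $M$ over $Q'$ with $n$ columns and $FM=M$. Approximate it by a polynomial with $FM_k=M_k$. Passing to $L$ again adds the same number of copies of $1$ to both terms.

For (2), approximate a representing loop by a polynomial with continuous coefficients, using a partition of unity, and pass to $L$. ∎

**Lemma 3.2.** *Let $D$ be a unital C\*-algebra, $d\in D$ positive, and $\mathcal E$ a real subspace of self-adjoint elements. If $d+\mathcal E$ contains no positive invertible element, then some state vanishes on $d$ and on $\mathcal E$.*

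*Proof.* Separate $d+\mathcal E$ from the open convex cone of positive invertible elements. This gives a nonzero positive functional that is $\le0$ on $d+\mathcal E$. It must vanish on $\mathcal E$, and then on $d$. ∎

### 3.2. Class $s=1$

**Proposition 3.3.** *Suppose that $e$ and $f$ are both zero or both nonzero. Then $\iota$ is surjective, and $\iota x\ge0$ implies $x\in K_0(Q)^++\mathbb Z([e]-[f])$.*

*Proof.* If $e=f=0$, then $Q'=Q$. Otherwise put $r=1-e-f$ and $B=C^*(e,f,r)$. Then $Q'$ is the full free product of $Q$ with $M_2\oplus\mathbb C$ (or with $M_2$, if $r=0$), amalgamated over $B$. For separable $A_1,A_2$ with a common finite-dimensional subalgebra $B$, the sequence

$$K_0(A_1)\oplus K_0(A_2)\to K_0(A_1*_BA_2)\to K_1(B)=0$$

is exact [Th, Theorem 2.7]. This proves surjectivity.

Let $\iota x\ge0$, and take $F,n,L$ from Lemma 3.1. In a representation of $Q$ on $H$, consider vectors

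$$\xi=(\xi',\xi'')\in(eH)^{2n},\qquad\eta=(\eta',\eta'')\in(fH)^{2n},\qquad\omega\in(rH)^n.$$

The formula

$$\lambda(\xi,\eta,\omega)=L_0(\xi'+\eta''+\omega)+L_1\eta'+L_2\xi''$$

defines a matrix $\lambda=F\lambda$ over $Q$. We claim that there are a Hermitian $\kappa\in M_{2n}(\mathbb C)$ and $c>0$ such that, in all representations,

$$\|\lambda(\xi,\eta,\omega)\|^2-\langle\xi,\kappa\xi\rangle+\langle\eta,\kappa\eta\rangle\ge c\,\|(\xi,\eta,\omega)\|^2. \tag{3.1}$$

Suppose not. Apply Lemma 3.2 in the corresponding corner of $M_{5n}(Q)$. We obtain a separable representation and a unit vector with $\lambda(\xi,\eta,\omega)=0$ and $\langle\xi_i,\xi_j\rangle=\langle\eta_i,\eta_j\rangle$ for all $i,j$. Add countably many copies of a faithful separable representation. Then $\xi_i\mapsto\eta_i$ extends to a unitary $v:eH\to fH$. In the resulting representation of $Q'$, the pencil $L$ annihilates the nonzero vector $\xi'+\eta''+\omega$. This contradiction proves (3.1).

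Let $\Pi$ be the spectral projection of $\kappa$ for $[0,\infty)$, and let $m$ be its rank. By (3.1), $\lambda$ is bounded below on the vectors with $\Pi\xi=\xi$ and $\Pi\eta=0$. Hence

$$[F]-m[e]-(2n-m)[f]-n[r]\in K_0(Q)^+.$$

The left side is $x+(n-m)([e]-[f])$. ∎

### 3.3. Class $s=2$

Call $\kappa\in M_n(\mathbb C)$ a *mass* for a pencil $L$ with $n$ columns if the quadratic form

$$\|L_+\xi+L_-\eta\|^2+\|a_-\xi\|^2+\|a_+\eta\|^2-\operatorname{Re}\langle\xi,\kappa\eta\rangle\qquad(\xi,\eta\in H^n) \tag{3.2}$$

is given by a positive invertible element of $M_{2n}(Q)$. This condition is convex in $\kappa$ and open in $(L_+,L_-,\kappa)$.

Let $k_0=\chi(g)$, where $\chi$ is $0$ on $(-\infty,-\delta]$, is $1$ on $[\delta,\infty)$, and is affine in between. For $t\in[0,1]$ put

$$k_t=(1-t)k_0+tp,\qquad L^{t,\kappa}=L_+k_t\kappa+L_-(1-k_t). \tag{3.3}$$

The matrix $L^{0,\kappa}$ has entries in $Q$, and $L^{1,\kappa}=L\,(p\kappa+1-p)$. When $g=0$, the subspaces $\{(k_t\zeta,(1-k_t)\zeta)\}$ trace half of the geodesic of [KZ, §4.2], from an eigenspace of $\sigma_1$ to $\Gamma$.

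**Lemma 3.4.** *Every left-invertible pencil has a mass. If $\kappa$ is an invertible mass, then $L^{t,\kappa}$ is left-invertible for all $t\in[0,1]$.*

*Proof.* Suppose there is no mass. Lemma 3.2 gives a representation of $Q$ and a unit vector $(\xi,\eta)$ with

$$L_+\xi+L_-\eta=0,\qquad a_-\xi=0=a_+\eta,\qquad\langle\xi_i,\eta_j\rangle=0\ \text{ for all } i,j.$$

Let $p$ project onto the closed span of $a_+H$ and the $\xi_i$. This span is orthogonal to $a_-H$ and to the $\eta_j$. So $p$ defines a representation of $Q'$ in which $L(\xi+\eta)=0$ and $\xi+\eta\ne0$. Thus $L$ is not left-invertible.

For the second claim, work in a faithful representation of $Q'$. Given $\zeta\in H^n$, put $\xi=k_t\kappa\zeta$ and $\eta=(1-k_t)\zeta$. Then $a_-\xi=0=a_+\eta$, and

$$\langle\xi,\kappa\eta\rangle=\langle\kappa\zeta,\,k_t(1-k_t)\kappa\zeta\rangle\ge0.$$

So (3.2) bounds $\|L^{t,\kappa}\zeta\|^2$ from below by a positive multiple of $\|\xi\|^2+\|\eta\|^2$. Since $\zeta=\kappa^{-1}\xi+\eta$, the claim follows. ∎

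**Proposition 3.5.** *The group $K_0(Q\langle p\rangle)$ is generated by $\iota K_0(Q)$ and $[p]$. If $\iota x\ge0$, then $x\ge0$.*

*Proof.* Represent a given class by a loop $L_z$ as in Lemma 3.1. By convexity and a partition of unity, there is a continuous loop of masses $\kappa_z$. Singular complex matrices have real codimension two, so a small perturbation makes every $\kappa_z$ invertible.

The matrices $L_z^{t,\kappa_z}$ are left-invertible, and they are invertible at $t=1$. Invertibility is both open and closed among left-invertible matrices, so they are invertible for all $t$. At $t=0$ we have a loop in $GL_n(Q)$. Hence the Bott classes of $L_z$ and of $p\kappa_z+1-p$ add up to an element of $\iota K_0(Q)$. The second of these classes is $[p]$ times the winding number of $\det\kappa_z$. This proves the first claim.

Now let $\iota x\ge0$. Take $F,n,L$ from Lemma 3.1 and an invertible mass $\kappa$. Then $L^{0,\kappa}=FL^{0,\kappa}$ is left-invertible over $Q$, so $x=[F]-n[1]\ge0$. ∎

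## 4. From interpolation to linear inequalities

From now on $G$ is a countable, directed, weakly divisible interpolation group. An *ideal* is a directed convex subgroup, and $\langle x\rangle$ is the ideal generated by $x\in G^+$.

### 4.1. Standard facts

We use the following properties of interpolation groups; see [Go, Chapter 2]. Interpolation holds for finite sets, and $G^+$ has Riesz decomposition and refinement. The ideals form a distributive lattice under sum and intersection, with $(I+J)^+=I^++J^+$. Each quotient $G/J$ is partially ordered by the image of $G^+$. Moreover,

$$(G^++I)\cap(G^++J)=G^++(I\cap J). \tag{4.1}$$

Indeed, if $x+i\ge0$ and $x+j\ge0$ with $i\in I^+$ and $j\in J^+$, interpolate between $\{0,-x\}$ and $\{i,j\}$.

The group $G_{\mathbb Q}=G\otimes\mathbb Q$, with positive cone $\{x/n:x\in G^+,\ n\ge1\}$, is a direct limit of copies of $G$. It therefore has interpolation. For $d=x/n$ with $x\in G^+$, we put $\langle d\rangle=\langle x\rangle\subset G$; this does not depend on the choice of $x$ and $n$.

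We also need three consequences of the lemmas of Gordan and Dickson. Here $E$ is a finitely generated abelian group.

- **(F1)** Under a homomorphism defined on $E$, the preimage of a finitely generated monoid, or of a finitely generated rational cone, is a finitely generated monoid. Finite intersections of finitely generated submonoids of $E$ are finitely generated.
- **(F2)** Grade a finitely generated submonoid of $E\oplus\mathbb Z$ by the last coordinate. The elements of any given degree form a finite union of translates of the degree-zero part, which is finitely generated.
- **(F3)** If $X$ lies in a finite union of translates of a finitely generated monoid $M$, then $X\subset Y+M$ for some finite $Y\subset X$.

### 4.2. A Hahn–Banach theorem

Let $S$ be an ideal generated by one positive element. Write $x\gg0$ if $x\ge0$ and $S\subset\langle x\rangle$. The next lemma is well known in various forms; compare [We, Lemma 1.9] and [OPR, §3].

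**Lemma 4.1.**

1. *Given $x_1,\dots,x_r\gg0$ and $m\ge1$, there is $\epsilon\in G^+$ with $\langle\epsilon\rangle=S$ and $m\epsilon\le x_i$ for all $i$.*
2. *Let $\langle\epsilon\rangle=S$ and $n\ge1$. Every $t\in S^+$ has the form $t=nd+\rho$ with $d\in S^+$ and $0\le\rho\le\epsilon$.*

*Proof.* (1) A generator $y$ of $S$ is a sum of elements $y_l$ with $0\le y_l\le x_1$. Interpolating between the $y_l$ and $\{y,x_1\}$ gives a generator below $y$ and $x_1$. Repeat for $x_2,\dots,x_r$. Finally, by (1.2), each generator $y$ satisfies $2y'\le y\le3y'$ for another generator $y'$. Iterate this step.

(2) Choose a generator $\epsilon'$ with $n\epsilon'\le\epsilon$, and write $t=\sum_lt_l$ with $0\le t_l\le\epsilon'$. A common refinement of the decompositions $\epsilon'=t_l+(\epsilon'-t_l)$ gives $\epsilon'=\sum c_i$ and $t=\sum m_ic_i$, with $c_i\ge0$ and integers $m_i\ge0$. Take $d=\sum\lfloor m_i/n\rfloor c_i$. ∎

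**Proposition 4.2.** *For $i=1,\dots,r$, let $h_i\in G$, let $j_i$ be a nonzero integer, and let $J_i$ be an ideal. Assume that*

1. *there is $b\in G$ with $h_i+j_ib\in G^++J_i+S$ for all $i$;*
2. *whenever $\sum k_ij_i=0$ for nonnegative integers $k_i$, not all zero, the element $\sum k_ih_i$ is congruent modulo $\sum_{k_i>0}J_i$ to an element $\gg0$.*

*Then there is $\bar p\in G$ with $h_i+j_i\bar p\in G^++J_i$ for all $i$.*

*Proof.* Replacing $h_i$ by $h_i+j_ib$, we may take $b=0$. The tuples $(k_i)$ in (2), together with zero, form a finitely generated monoid. By adding a sufficiently large element of $J_i^+$ to each $h_i$, we can therefore arrange that (1) and (2) hold with all $J_i=0$. It suffices to treat that case.

Let $X\subset G\oplus\mathbb Z$ be the set of nonempty sums of the pairs $(h_i,j_i)$. We prove by induction on $n$ that some $\bar p\in S$ satisfies

$$h+j\bar p\gg0\quad\text{for all }(h,j)\in X\text{ with }|j|\le n. \tag{4.2}$$

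For $n=0$ this is assumption (2). Let $n\ge1$. After a translation we may assume that $\bar p=0$ works for $n-1$. By (F2), it is enough to satisfy (4.2) on a finite set $Y\subset X$ of pairs with $0<|j|\le n$.

If $(h,j),(h',j')\in Y$ and $j>0>j'$, then $|j+j'|<n$, so $h+h'\gg0$. By Lemma 4.1, choose a generator $\epsilon$ of $S$ such that $4\epsilon\le h+h'$ for all such pairs, and $2\epsilon\le h$ for all $(h,j)\in Y$ with $|j|<n$. Put $\tilde h=h-2\epsilon$. By assumption (1), there is $a\in S^+$ with $\tilde h+a\ge0$ throughout $Y$.

Interpolation now gives $t$ with $-a\le t\le a$ and

$$\tilde h+t\ge0\quad(j>0),\qquad\tilde h-t\ge0\quad(j<0).$$

Next, interpolate an element $t_+$ above $\{0,t\}$ and below

$$\{a\}\cup\{\tilde h+t:0<j<n\}\cup\{\tilde h:-n<j<0\}.$$

Put $t_-=t_+-t$. Then $t_\pm\in S^+$. We have $t_-\le\tilde h$ for $0<j<n$, and $t_+\le\tilde h$ for $-n<j<0$.

Write $t_\pm=nd_\pm+\rho_\pm$ as in Lemma 4.1, and set $\bar p=d_+-d_-$. For $0<j<n$,

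$$h+j\bar p\ge h-t_-\ge2\epsilon.$$

For $j=n$,

$$h+n\bar p=(\tilde h+t)+2\epsilon-\rho_++\rho_-\ge\epsilon.$$

Negative $j$ are treated symmetrically. This proves (4.2). Taking $n=\max|j_i|$ completes the proof. ∎

## 5. From ordered groups to charts

A positive homomorphism $K_0(A)\to G$ is not enough to sustain an induction. Suppose that two projections $e,f$ take values in ideals of $G$ with zero intersection. Then $eAf$ must vanish in the limit, so the finite stages have to keep track of quotients. We also need finite-dimensional representations, which will provide room for rounding errors.

**Definition 5.1.** A *chart* on a separable unital C\*-algebra $A$ consists of the following data.

- A finite set $\Lambda$ and weights $d_\alpha\in G_{\mathbb Q}^+$ for $\alpha\in\Lambda$. For $T\subset\Lambda$ we put $J_T=\sum_{\alpha\notin T}\langle d_\alpha\rangle$.
- Ideals $I_T\subset A$ that decrease as $T$ increases, with $I_\emptyset=A$. We put $A_T=A/I_T$ and $A_\alpha=A_{\{\alpha\}}$.
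- Functionals $\nu_\alpha\in\mathcal C(A_\alpha)$ and homomorphisms $\phi_T:K_0(A_T)\to G/J_T$.

We suppress quotient maps from the notation. The data must satisfy, for all $T$:

- **(C1)** $A_T$ is RFD, and $\nu_T=\sum_{\alpha\in T}\nu_\alpha$ is interior in $\mathcal C(A_T)$.
- **(C2)** For $T'\subset T$, the maps $\phi_T$ and $\phi_{T'}$ commute with the quotient maps.
- **(C3)** $\phi_T(K_0(A_T)^+)$ lies in a finitely generated submonoid of $(G/J_T)^+$.
- **(C4)** $\phi_T(x)=\sum_{\alpha\in T}\nu_\alpha(x)\,d_\alpha$ in $(G/J_T)_{\mathbb Q}$.

The *global map* $\phi:K_0(A)\to G$ is the positive homomorphism induced by $\phi_\Lambda$. The chart is *glued* if $I_T=\bigcap_{\alpha\in T}I_{\{\alpha\}}$ for all $T$.

Note that $J_{T\cap T'}=J_T+J_{T'}$.

**Proposition 5.2.** *If $A$ has a chart, then it has a glued chart with the same global map.*

The proof is given in the Appendix. We shall also use three elementary operations on charts.

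**Matrices.** A chart on $A$ induces one on $M_n(A)$, through $K_0(M_n(A))=K_0(A)$.

**A new summand.** Given $y\in G^+$, pass to $A\oplus\mathbb C$. Add an index $*$ with weight $y$ and with the rank functional on $\mathbb C$. For $T\subset\Lambda$, the quotients for $T\cup\{*\}$ and $T$ are $A_T\oplus\mathbb C$ and $A_T$. The corresponding maps are $(x,m)\mapsto\phi_T(x)+my$ and the reduction of $\phi_T$ modulo $\langle y\rangle$. This is a chart whose global map extends $\phi$ and takes the value $y$ on a projection.

**Splitting the weights.** Let $T_\beta$, for $\beta$ in a finite set $\Lambda'$, be nonempty subsets of $\Lambda$. Let $d'_\beta\in G_{\mathbb Q}^+$, and let $c_{\alpha\beta}>0$ be rational numbers for $\alpha\in T_\beta$, such that

$$d_\alpha=\sum_{\beta:\ \alpha\in T_\beta}c_{\alpha\beta}\,d'_\beta\qquad(\alpha\in\Lambda).$$

Put $\nu'_\beta=\sum_{\alpha\in T_\beta}c_{\alpha\beta}\nu_\alpha$. To $T'\subset\Lambda'$ assign the quotient $A_T$, where $T=\bigcup_{\beta\in T'}T_\beta$. The new ideal $J'_{T'}$ contains $J_T$, so we may define $\phi'_{T'}$ by reducing $\phi_T$.

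This is a chart with the same global map. Indeed, (C1) holds because any combination of the $\nu_\alpha$, $\alpha\in T$, with positive coefficients is interior. The other conditions follow by reduction modulo $J'_{T'}$.

## 6. Extension of charts for $s=1$

**Proposition 6.1.** *Let $A$ have a chart, and let $e,f\in A$ be orthogonal projections with $\phi[e]=\phi[f]$. Then $A\langle v\rangle$ has a chart whose global map $\phi'$ satisfies $\phi'\iota=\phi$.*

*Proof.* Put $\lambda_\alpha=\nu_\alpha([e]-[f])$. By (C4), $\sum\lambda_\alpha d_\alpha=0$. Refinement in $G_{\mathbb Q}^+$ gives elements $d_{\alpha\alpha'}\ge0$, indexed by the pairs with $\lambda_\alpha>0>\lambda_{\alpha'}$, such that

$$\lambda_\alpha d_\alpha=\sum_{\alpha'}d_{\alpha\alpha'},\qquad|\lambda_{\alpha'}|\,d_{\alpha'}=\sum_\alpha d_{\alpha\alpha'}.$$

Split the weights as follows. Keep the indices with $\lambda_\alpha=0$. Replace the others by the pairs $\{\alpha,\alpha'\}$, with weights $d_{\alpha\alpha'}$ and functionals $\nu_\alpha/\lambda_\alpha+\nu_{\alpha'}/|\lambda_{\alpha'}|$. We may thus assume that $\nu_\alpha[e]=\nu_\alpha[f]$ for every $\alpha$.

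As quotients of $A\langle v\rangle$ take the algebras $A_T\langle v\rangle$. By Lemma 2.5 they are RFD, and Proposition 3.3 applies to them. If $\iota x=0$, that proposition gives $\pm\phi_T(x)\ge0$, so $\phi_T(x)=0$. Hence $\phi_T$ descends to $K_0(A_T\langle v\rangle)$, and the image of the positive cone is unchanged.

A finite-dimensional representation of $A_T$ extends exactly when $e$ and $f$ have equal rank. So

$$\mathcal C(A_T\langle v\rangle)=\{\mu\in\mathcal C(A_T):\mu[e]=\mu[f]\}.$$

The functionals $\nu_T$ therefore descend and remain interior. This gives (C1)–(C4). ∎

## 7. Extension of charts for $s=2$

**Proposition 7.1.** *Let $A$ have a chart, and let $g=g^*\in A$. For all but countably many $\delta>0$, the algebra $A\langle p\rangle$ has a chart whose global map $\phi'$ satisfies $\phi'\iota=\phi$.*

The proof occupies this section. We first find a rational candidate for $\phi'[p]$ that satisfies all the required inequalities with a margin. The margin grows with the coefficient of $[p]$, which reduces the problem to finitely many inequalities. These are solved by Proposition 4.2.

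By Proposition 5.2 we may assume that the chart is glued. Excluding countably many $\delta$, we arrange that every $A'_T=A_T\langle p\rangle$ is RFD, and that $\delta$ differs from the distance between $0$ and the spectrum of $g$ in each $A_\alpha$.

### 7.1. A rational solution

Let $T_0$ be the set of $\alpha$ for which the spectrum of $g$ in $A_\alpha$ misses $[-\delta,\delta]$. Because the chart is glued, $A'_T=A_T$ for all $T\subset T_0$. Put $S=J_{T_0}$, and let $b\in G$ be a lift of $\phi_{T_0}[p]$. For $\alpha\in T_0$ put $\mu_\alpha=\nu_\alpha[p]$.

If $\alpha\notin T_0$, the spectrum of $g$ in $A_\alpha$ meets $(-\delta,\delta)$. Since $A_\alpha$ is RFD, $g$ has an eigenvalue in this interval in some finite-dimensional representation. That representation has two extensions to $A'_\alpha$ in which $p$ has different ranks. Since $\nu_\alpha$ is interior, it too has extensions in $\mathcal C(A'_\alpha)$ with different values on $[p]$. By convexity, there are rational numbers $\mu_\alpha$ and a common rational $\gamma>0$ such that all rational values in $[\mu_\alpha-2\gamma,\mu_\alpha+2\gamma]$ occur.

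Define elements of $G_{\mathbb Q}$ by

$$q=\sum_{\alpha\in\Lambda}\mu_\alpha d_\alpha,\qquad\Delta=\gamma\sum_{\alpha\notin T_0}d_\alpha.$$

Then $\langle\Delta\rangle=S$, and $q-b\in S_{\mathbb Q}$ by (C4). Choose an integer $m\ge1$ and elements $q_0\in mb+S$ and $\Delta_0\in S^+$ whose images in $G_{\mathbb Q}$ are $mq$ and $m\Delta$.

By (C3), there is a finitely generated monoid $N\subset G^+$ whose image in $G/J_T$ contains $\phi_T(K_0(A_T)^+)$ for every $T$. Let $E\subset G$ be the group generated by $N$, $b$, $q_0$ and $\Delta_0$. Let $C\subset G_{\mathbb Q}^+$ be the rational cone generated by $N$ and the $d_\alpha$, and put $C_T=C+(J_T)_{\mathbb Q}$.

The inequalities to be solved are encoded by the monoids

$$W_T=\big\{(h,j)\in E\oplus\mathbb Z:\ h\bmod J_T=\phi_T(x)\ \text{ for some } x \text{ with }\ \iota x+j[p]\in K_0(A'_T)^+\big\}.$$

We call $j$ the *degree* of $(h,j)$. Every $(h,j)\in W_T$ satisfies

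$$h+jq-2|j|\Delta\in C_T,\qquad h+jb\in N+J_T+S. \tag{7.1}$$

For the first relation, evaluate the extensions of the $\nu_\alpha$, $\alpha\in T$, on $\iota x+j[p]$ and use (C4). For the second, pass to $A'_{T\cap T_0}=A_{T\cap T_0}$ and apply $\phi_{T\cap T_0}$. In addition, Proposition 3.5 gives

$$(h,0)\in W_T\ \Longrightarrow\ h\in G^++J_T. \tag{7.2}$$

### 7.2. Reduction to finitely many inequalities

By (F1), the monoid

$$Z_T=\{(h,j)\in E\oplus\mathbb Z:\ h+jq\in C_T,\ \ h+jb\in N+J_T+S\}$$

is finitely generated. It contains $W_T$ and $(\Delta_0,0)$.

Let $Z_T^0\subset E$ be its degree-zero part. Each generator of $Z_T^0$ has a positive multiple in $G^++J_T$. These multiples generate a monoid $M_T\subset G^++J_T$, and $Z_T^0$ is a finite union of translates of $M_T$. Since $Z_T^0\subset G^++J_T+S$, there is an integer $l\ge1$ with

$$Z_T^0+l\Delta_0\subset G^++J_T\quad\text{for all }T. \tag{7.3}$$

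Put $n=2lm$ and

$$D_T=Z_T+(2l\Delta_0,0),\qquad X_T=W_T\cup D_T,\qquad w_\pm=(2l\Delta_0\mp2lq_0,\ \pm n).$$

Then $X_T$ is a submonoid of $Z_T$, and $w_\pm\in D_T$. For $T'\subset T$ we have $X_T\subset X_{T'}$. By (7.2) and (7.3), the degree-zero part of $X_T$ lies in $G^++J_T$.

By (F2) and (F3), there is a finite set $Y_T\subset X_T$ such that every element of $X_T$ of degree $|j|\le n$ lies in $Y_T+M_T$.

**Lemma 7.2.** *The monoid generated by $Y_T$ and $M_T$ contains $w_+$, $w_-$ and $W_T$.*

*Proof.* Only the elements $w=(h,j)\in W_T$ with $|j|>n$ need attention. Suppose $j>n$, the other sign being symmetric. Put $r=\lfloor j/n\rfloor$ and

$$(h',j')=w-rw_+-(2l\Delta_0,0).$$

Then $0\le j'<n$ and

$$h'+j'q=h+jq-(r+1)n\Delta.$$

This lies in $C_T$ by (7.1), because $(r+1)n\le2j$. Also $h'+j'b\equiv h+jb$ modulo $S$. Hence $(h',j')\in Z_T$. So $w-rw_+$ is an element of $D_T$ of degree $j'$, and it lies in $Y_T+M_T$. ∎

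**Lemma 7.3.** *There is $\bar p\in G$ with $h+j\bar p\in G^++J_T$ for all $T$ and all $(h,j)\in Y_T$.*

*Proof.* The conditions of degree zero hold already. We apply Proposition 4.2 to the others. Its assumption (1) is part of the definition of $Z_T$.

For assumption (2), consider a nonempty sum $(z,0)$ of pairs of nonzero degree, taken from $Y_{T_1},\dots,Y_{T_k}$. Put $T=\bigcap T_i$, so that $J_T=\sum J_{T_i}$. Then $(z,0)\in X_T$, so $z\in G^++J_T$.

Each summand $(h,j)$ satisfies $h+jq-\Delta\in C_T$, by (7.1) or by the definition of $D_T$. Hence $z-\Delta\in C_T$. It follows that some positive multiple of $z$ dominates $\Delta_0$ modulo $J_T$. Adding a sufficiently large element of $J_T^+$ to $z$ therefore gives an element $\gg0$. ∎

### 7.3. The new chart

By Proposition 3.5, every element of $K_0(A'_T)$ has the form $\iota x+j[p]$. Set

$$\phi'_T(\iota x+j[p])=\phi_T(x)+j\bar p.$$

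By Lemmas 7.2 and 7.3, the right side lies in a fixed finitely generated submonoid of $(G/J_T)^+$ whenever $\iota x+j[p]\ge0$. In particular, if $\iota x+j[p]=0$, then the right side is both $\ge0$ and $\le0$. So $\phi'_T$ is well defined, and (C2) and (C3) hold.

It remains to choose the functionals. The inequalities for $w_\pm$ with $T=\Lambda$ give $-\Delta\le\bar p-q\le\Delta$ in $G_{\mathbb Q}$. Apply Riesz decomposition to

$$0\le\bar p-q+\Delta\le\sum_{\alpha\notin T_0}2\gamma\,d_\alpha.$$

This yields decompositions $d_\alpha=d_\alpha^++d_\alpha^-$ in $G_{\mathbb Q}^+$ with

$$\bar p=\sum_{\alpha\in T_0}\mu_\alpha d_\alpha+\sum_{\alpha\notin T_0}\big((\mu_\alpha+\gamma)\,d_\alpha^++(\mu_\alpha-\gamma)\,d_\alpha^-\big). \tag{7.4}$$

Replace each $\alpha\notin T_0$ by two indices $\alpha^\pm$ with weights $d_\alpha^\pm$. To a set of new indices assign $A'_T$ and the reduction of $\phi'_T$, where $T$ is the underlying set of old indices. As in Section 5, this preserves (C2) and (C3). Give $\alpha^\pm$ the extension of $\nu_\alpha$ that takes the value $\mu_\alpha\pm\gamma$ on $[p]$. Then (C4) follows from (7.4).

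For (C1), let $\nu'$ be the sum of the functionals over a set of new indices, with underlying set $T$. Its restriction to $K_0(A_T)$ is interior. If $T\subset T_0$, there is nothing more to prove.

Otherwise, the values $\mu_\alpha\pm\gamma$ can be moved by $\gamma$ in either direction. So $\nu'\pm\theta\in\mathcal C(A'_T)$ for a functional $\theta$ that vanishes on $K_0(A_T)$ and has $\theta[p]=\gamma$. Let $\sigma\in\mathcal C(A'_T)$. For a small rational $\varepsilon>0$, the restriction of $\nu'-\varepsilon\sigma$ lies in $\mathcal C(A_T)$, and so it extends to some $\sigma'\in\mathcal C(A'_T)$. By Proposition 3.5,

$$\nu'=\varepsilon\sigma+\sigma'+c\,\theta$$

for some rational $c$. For a small rational $t>0$ we obtain

$$\nu'-t\varepsilon\sigma=t\sigma'+\big((1-t)\nu'+tc\,\theta\big)\in\mathcal C(A'_T).$$

Thus $\nu'$ is interior. This completes the proof of Proposition 7.1. ∎

## 8. Realization for all weakly divisible groups

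**Theorem 8.1.** *Let $G$ be a countable, directed, weakly divisible interpolation group. There is a separable C\*-algebra $A$ of real rank zero and stable rank one with $V(A)\cong G^+$ and $(K_0(A),K_0(A)^+)\cong(G,G^+)$.*

*Proof.* We construct a sequence $A^{(0)}\to A^{(1)}\to\cdots$ of separable unital algebras with charts whose global maps $\phi^{(k)}$ are compatible. The connecting maps need not be unital or injective. Start with $A^{(0)}=0$ and the empty chart. There are three kinds of task.

(a) *An element $y\in G^+$.* Add a summand $\mathbb C$ with value $y$.

(b) *Two classes in some $V(A^{(k)})$ with the same image under $\phi^{(k)}$.* At a later stage, pass to a matrix algebra in which they are represented by orthogonal projections. Then apply Proposition 6.1.

(c) *An element $g$ of a fixed countable dense subset of $A^{(k)}_{\rm sa}$, a rational $\lambda\ne0$, and a rational $\varepsilon>0$.* At a later stage $k'$, apply Proposition 7.1 to $g+\lambda1_{A^{(k')}}$ with $2\delta<\varepsilon$.

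Each stage creates only countably many tasks. We can therefore schedule them so that all are carried out. Let $A$ be the inductive limit, and let $1_k\in A$ be the image of the unit of $A^{(k)}$.

The maps $\phi^{(k)}$ induce a homomorphism $V(A)=\varinjlim V(A^{(k)})\to G^+$. It is surjective by (a) and injective by (b). Since $(1_k)$ is an approximate unit of projections, $K_0(A)$ is the Grothendieck group of $V(A)$. This group is $G$.

In task (c), formula (2.1) gives an invertible self-adjoint element $g'$ of $1_{k'}A1_{k'}$ within $\varepsilon$ of $g+\lambda1_{k'}$. Then $g'+\lambda(1-1_{k'})$ is invertible in the unitization of $A$ and lies within $\varepsilon$ of $g+\lambda$. Hence $A$ has real rank zero.

The corners $1_kA1_k$ have real rank zero [BP], and they have cancellation because $V(A)$ is cancellative. A unital C\*-algebra with these two properties has stable rank one [Bl, §6.5]. Stable rank one passes to the inductive limit $A$ of these corners. ∎

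**Corollary 8.2.** *A partially ordered abelian group with order unit $(G,u)$ is isomorphic to $(K_0(B),[1_B])$ for some simple, separable, unital C\*-algebra $B$ of real rank zero and stable rank one if and only if $G$ is a countable simple Riesz group.*

*Proof.* Necessity follows from the facts recalled in Section 1.1, since every nonzero projection in a simple algebra is full.

For sufficiency, use a matrix algebra if $G\cong(\mathbb Z,\mathbb Z^+)$. Otherwise $G$ is weakly divisible. Take $A$ from Theorem 8.1, and let $B$ be the corner of a matrix algebra over $A$ cut out by a projection of class $u$. Ideals in algebras of real rank zero are generated by their projections, so $A$ is simple. The corner $B$ is therefore full and simple. It has the same ordered $K_0$-group as $A$, and it inherits real rank zero and stable rank one. ∎

Combining Theorem 8.1 with the characterization of weak divisibility in [PR] gives the corresponding statement without simplicity.

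**Corollary 8.3.** *Consider the separable C\*-algebras of real rank zero and stable rank one that have no representation whose image contains a nonzero compact operator. Their ordered $K_0$-groups are exactly the countable, directed, weakly divisible interpolation groups.*

*Example 8.4.* The perforated simple Riesz groups of rank one constructed by Pardo [Pa] are the full ordered $K_0$-groups of simple unital C\*-algebras of real rank zero and stable rank one.

*Remark 8.5.* Weak divisibility enters only through Lemma 4.1. Theorem 8.1 does not decide whether every non-simple interpolation group that fails (1.2) can be realized. It does not address non-cancellative refinement monoids, since the induction records only classes in $K_0$. The algebras are built from full universal constructions, and we make no claim that they are nuclear.

## 9. Appendix: proof of Proposition 5.2

The new index set $\Lambda'$ consists of the nonempty subsets $U\subset\Lambda$, with ideals $I_U$ and functionals $\nu_U$. For $\Theta\subset\Lambda'$ put

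$$A_\Theta=A\Big/\bigcap_{U\in\Theta}I_U.$$

This algebra is RFD. Each of its irreducible representations has prime kernel, and so factors through some $A_U$ with $U\in\Theta$. Hence $\sum_{U\in\Theta}\nu_U$ is interior, which is (C1). It remains to construct the weights and the maps $\phi_\Theta$.

Suppose first that $\Theta$ is nonempty and *hereditary*, that is, closed under passing to nonempty subsets. Put $O_U=\bigcap_{\alpha\in U}\langle d_\alpha\rangle$. Distributivity gives

$$J_\Theta^\infty:=\bigcap_{T\in\Theta}J_T=\sum_{U\in\Lambda'\setminus\Theta}O_U. \tag{9.1}$$

For $x\in K_0(A_\Theta)$, the classes $\phi_T(x)$, $T\in\Theta$, agree pairwise modulo $J_T+J_{T'}$, by (C2). The Chinese remainder theorem holds in a distributive lattice of subgroups. So these classes define a homomorphism $\chi_\Theta:K_0(A_\Theta)\to G/J_\Theta^\infty$. By (C4),

$$\chi_\Theta(x)=\sum_{\{\alpha\}\in\Theta}\nu_\alpha(x)\,d_\alpha\quad\text{in }(G/J_\Theta^\infty)_{\mathbb Q}. \tag{9.2}$$

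Let $E_\Theta$ be the image of $K_0(A_\Theta)$ under the map whose components are the $\phi_T$, $T\in\Theta$, and the $\nu_\alpha$, $\{\alpha\}\in\Theta$. This group is finitely generated, by (C3) and because each $\nu_\alpha$ has cyclic image. The map $\chi_\Theta$ factors through it.

Let $N_\Theta\subset E_\Theta$ consist of the elements whose $T$-components all lie in the monoids provided by (C3). This monoid is finitely generated by (F1), and it contains the image of $K_0(A_\Theta)^+$. By (4.1), $\chi_\Theta$ is positive on it.

The ideals $O_U$ need not be singly generated, so we approximate them. Consider families $c=(c_U)$ with $c_U\in O_U^+$ and $\langle c_{\{\alpha\}}\rangle=\langle d_\alpha\rangle$. Put

$$J_\Theta^c=\sum_{U\in\Lambda'\setminus\Theta}\langle c_U\rangle.$$

By (9.1), these ideals form a directed family with union $J_\Theta^\infty$.

The groups $E_\Theta$ are finitely presented, and there are finitely many of them. For large $c$, each $\chi_\Theta$ therefore lifts to a homomorphism $E_\Theta\to G/J_\Theta^c$. We also require positivity on $N_\Theta$, formula (9.2), and compatibility with the coordinate projections $E_\Theta\to E_{\Theta'}$ for hereditary $\Theta'\subset\Theta$. These amount to finitely many equations and inequalities, all valid modulo the ideals $J^\infty$. They therefore hold after $c$ is enlarged. This defines $\phi_\Theta$. Its values lie in the image of $\sum_\alpha\langle d_\alpha\rangle$, because those of $\chi_\Theta$ do, so it is also compatible with the zero map for $\Theta'=\emptyset$.

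Choose a small rational $\varepsilon>0$ and define the new weights by

$$d'_U=\varepsilon c_U\quad(|U|\ge2),\qquad d'_{\{\alpha\}}=d_\alpha-\sum_{U\ni\alpha,\ |U|\ge2}d'_U\ \ge\ d_\alpha/2.$$

Then $\langle d'_U\rangle=\langle c_U\rangle$ for all $U$, and $d_\alpha=\sum_{U\ni\alpha}d'_U$. Modulo $J_\Theta^c$, the right side of (9.2) thus equals $\sum_{U\in\Theta}\nu_U(x)\,d'_U$. This is (C4).

Finally, an arbitrary $\Theta$ has the same algebra $A_\Theta$ as its hereditary closure $\overline\Theta$, and $J^c_\Theta\supset J^c_{\overline\Theta}$. Define $\phi_\Theta$ by reducing $\phi_{\overline\Theta}$. Conditions (C2)–(C4) are preserved, and the chart is glued by construction. For $\Theta=\Lambda'$ we have $J^\infty_\Theta=0$ and $\chi_\Theta=\phi_\Lambda$, so the global map is unchanged. ∎
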